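\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\diff}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Water waves of finite depth with strong surface tension]{Long time behavior of three-dimensional water waves of finite depth with strong surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small, smooth and localized solutions of the three-dimensional gravity-capillary water waves system over a flat bottom are global and scatter, for every Bond number greater than $1/3$.
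\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the gravity-capillary water waves system
\begin{equation}\label{eq:main}
\left\{\begin{aligned}
\partial_th&=G(h)\psi,\\
\partial_t\psi&=-h+\tau\operatorname{div}\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\frac12|\nabla\psi|^2+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)},
\end{aligned}\right.
\end{equation}
on $\R_t\times\R^2_x$, with $\tau>1/3$ and with data
\begin{equation}\label{eq:initial}
(h,\psi)(0)=(h_0,\psi_0).
\end{equation}
The fluid is irrotational and fills the region $-1<y<h(t,x)$. The function $\psi$ is the trace of the velocity potential on the surface, and $G(h)$ is the Dirichlet--Neumann operator with a Neumann condition at the bottom \cite{Za,La}. Depth and gravity are normalized to $1$, so $\tau$ is the Bond number.

Small localized solutions are known to be global in infinite depth, with gravity alone \cite{GMS1,Wu}, with surface tension alone \cite{GMS2}, and with both \cite{DIPP}. Over a flat bottom, X.~Wang proved global existence with gravity alone \cite{Wa1} and with surface tension alone \cite{Wa2}. When both forces act in finite depth, the existence results for general small data that we know of hold on long but finite time intervals, see \cite{La,MZZ}.

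The range $\tau>1/3$, called strong surface tension, has three difficulties. The nonlinearity is quadratic and linear waves decay like $1/t$, which is not integrable. There are three-wave resonances, and they degenerate at low frequency, where the dispersion approaches that of the wave equation. Finally, there are fully localized solitary waves of arbitrarily small energy \cite{GS,BGSW}, close to the lumps of the KP-I equation, so small energy does not imply decay. We show that smallness in a weighted norm does.

Set
\[
G_0=|D|\tanh|D|,\qquad \Lambda=\sqrt{1+\tau|D|^2},\qquad \om=\Lambda G_0^{1/2},
\]
and define the complex unknown and its profile by
\[
v=\Lambda h+iG_0^{1/2}\psi,\qquad f=e^{it\om}v .
\]
Let $\Omega=x_1\partial_2-x_2\partial_1$. For $\la\in2^{\mathbb Z}$, let $g_\la$ be the Littlewood--Paley piece of $g$ at frequency $\la$, and put $g^{[\la]}(\xi)=\widehat{g_\la}(\la\xi)$. We use the norms
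\begin{gather*}
\|g\|_W=\|xg\|_{H^{-1/2}}+\|\om^{-1}\Omega^2g\|_{L^2},\qquad
\|F\|_Y=\|F\|_{H^{11/12}}+\|\jb\Omega^{11/6}F\|_{L^2},\\
\|g\|_Z=\sup_\la\la^{1/12}\jb\la^{20}\|g^{[\la]}\|_Y,\qquad
\beta(t)=\sum_\la\la^{1/8}\jb\la^6\|v_\la(t)\|_{L^\infty}.
\end{gather*}
The system is reversible, so we state the estimates for $t\ge0$.

\begin{theorem}\label{th:main}
Let $\tau>1/3$, let $N_0\ge10^4$ be a multiple of $3$, and let $p_0=1/N_0$. There is $\bar\e=\bar\e(\tau,N_0)>0$ with the following property. If $h_0,\psi_0$ are real Schwartz functions and
\begin{equation}\label{data}
\|(h_0,\psi_0)\|_{H^{N_0+1}}+\|\jb x^2(h_0,\psi_0)\|_{H^2}=\e_0\le\bar\e,
\end{equation}
then \eqref{eq:main}--\eqref{eq:initial} has a unique global solution $(h,\psi)\in C(\R;H^\infty(\R^2))$. It satisfies
\begin{equation}\label{bounds}
\jb t^{-p_0}\big(\|v\|_{H^{N_0}}+\|f\|_W\big)+\|f\|_Z+\int_{t/2}^t\beta(s)\diff s\lesssim\e_0
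\end{equation}
and
\begin{equation}\label{decay}
\jb t^{1/2}\|v\|_{W^{10,4}}+\jb t^{1-7p_0}\big(\|h\|_{W^{1,\infty}}+\|\nabla\psi\|_{L^\infty}\big)\lesssim\e_0 .
\end{equation}
Moreover, there is $f_\infty\in H^{10}$ such that
\begin{equation}\label{scat}
\|v(t)-e^{-it\om}f_\infty\|_{H^{10}}\lesssim\e_0\jb t^{-1/1000}.
\end{equation}
\end{theorem}

We take the local theory from the literature. Data in $H^\infty$ with $\inf(1+h_0)>0$ give a unique local solution \cite{ABZ}. By the blow-up criterion of \cite{dPN}, it continues in $H^\infty$ as long as $\|(h,\psi)\|_{H^{10}}$ stays bounded and $1+h$ stays away from zero. In Sections \ref{s:decay}--\ref{s:beta} we work on an interval $[0,T^*]$ and assume that
\begin{equation}\label{boot}
\|v\|_X:=\sup_{0\le t\le T^*}\Big(\jb t^{-p_0}\big(\|v\|_{H^{N_0}}+\|f\|_W\big)+\|f\|_Z+\int_{t/2}^t\beta\Big)\le\e_1:=\e_0^{2/3}.
\end{equation}
Our task is to deduce
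\begin{equation}\label{improved}
\|v\|_X\le C\e_0 .
\end{equation}

The scheme is the one used by Saut and Y.~Wang \cite{SW} for the cubic fractional KdV equation, which builds on \cite{IP}. A Fourier-side norm of the profile stays bounded while the Sobolev and weighted norms grow slowly. Two features of \cite{SW} are essential here. The derivative in front of the nonlinearity disposes of the resonances at low frequency. The weighted norm is estimated by applying the inverse of that derivative to the scaling vector field. For \eqref{eq:main} the role of the derivative is played by $\om$, since the system reads $\partial_tv+i\om v=-i\om\N(v)$.

Three further steps are needed. First, the Hessian of the Hamiltonian and its inverse give all the energy estimates, without paradifferential calculus. Second, \eqref{eq:main} has no scaling symmetry. We show that the resulting defect is the sum of a nonresonant term and a null form, and we correct the vector field accordingly. Third, a single weight does not give sharp decay near $x=0$. We recover the sharp rate there in time average, from a Strichartz estimate for the corrected vector field.

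Several ideas come from other works. We use normal forms \cite{Sh} and integration by parts in frequency \cite{GMS1}. The same low frequency resonances occur for the Gross--Pitaevskii equation \cite{GNT2} and for KP-I \cite{HIT}. Splitting a quadratic term into a normal form and a null form is a known device for Klein--Gordon equations \cite{Ko,KOS}. Nonlinear corrections of vector fields appear in \cite{IKT,IS}. Time derivatives were used in energy estimates for capillary waves in \cite{RT}, and angular regularity was used for decay in \cite{DIPP,Wa1}.

We close the introduction with notation. Implicit constants may depend on $\tau$ and $N_0$. We write $\|\cdot\|_p$ for the $L^p$ norm, $\jb{g,g'}=\operatorname{Re}\int g\overline{g'}$, $g^+=g$ and $g^-=\bar g$. The letters $\la,\mu,\nu$ denote dyadic numbers. We set $g_\la=P_\la g=\chi(D/\la)g$, where $\chi$ is smooth, radial, supported in $\{1/2\le|\xi|\le2\}$, and $\sum_\la\chi(\xi/\la)=1$. Radial symbols are regarded as functions of $r=|\xi|$. The operator $\jb\Omega$ multiplies the $k$th angular mode by $\jb k$. The operator $S=x\cdot\nabla+2$ acts on Fourier transforms as $-\xi\cdot\nabla_\xi$. We also put
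\[
\|g\|_\B=\sum_\la\jb\la\|g_\la\|_\infty,\qquad \Gamma=\tfrac32\om-r\om'=\om\Big(\frac1{1+\tau r^2}-\frac r{\sinh2r}\Big).
\]
The condition $\tau>1/3$ enters only through the estimates
\begin{equation}\label{omega}
\om\sim r\jb r^{1/2},\qquad\om'\sim\jb r^{1/2},\qquad\om''\sim r\jb r^{-3/2},\qquad r\om'\le2\om,
\end{equation}
which are proved in Lemma \ref{le:convex}.

\section{Structure of the equation}

\subsection{Expansion of the nonlinearity}
A \emph{Mikhlin multiplier} is a smooth function $M$ on $\R^2\setminus\{0\}$, with values in the bounded operators between two Hilbert spaces, such that $|\xi|^{|\alpha|}\|\partial^\alpha M(\xi)\|$ is bounded for every $\alpha$. Then $M(D)$ is bounded on $L^p$ for $1<p<\infty$ \cite[Theorem 6.1.6]{BL}, and the kernels of $M(D)P_\la$ are uniformly bounded in $L^1$.

We define \emph{monomials} recursively. A monomial of degree one is a map $g\mapsto M(D)g^\pm$. If $\T_1,\T_2$ are monomials in disjoint sets of inputs and $\mathfrak b$ is a bounded bilinear map of Hilbert spaces, applied pointwise in $x$, then $M(D)\mathfrak b(\T_1,\T_2)$ is a monomial. Its degree is the number of inputs. An \emph{admissible series} is a sum $\sum_{k\ge2}\T_k(v,\dots,v)$, where $\T_k$ is a linear combination of monomials of degree $k$ whose coefficients have absolute sum at most $C^k$. All the maps $M$ and $\mathfrak b$ in the series must lie in fixed bounded sets.

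\begin{lemma}\label{le:holder}
Let $\T$ be a monomial of degree $k$. Measure at most one input in $\B$, measure some inputs in Lebesgue spaces as specified below, and measure all the others in $W^{1,4}$. Then $C^k$ times the product of these norms bounds
\begin{itemize}
\item[(a)] $\|\T\|_2$, if one input is measured in $L^2$, or two inputs in $L^4$;
\item[(b)] $\|\T\|_4$, if one input is measured in $L^4$.
\end{itemize}
\end{lemma}

\begin{proof}
Mikhlin multipliers map $\B$ into $W^{1,\infty}$. They preserve $W^{1,4}\subset L^\infty$, which is an algebra and a module over $W^{1,\infty}$. So a subexpression with no Lebesgue input is bounded in $W^{1,\infty}$ if it consists of the $\B$ input alone, and in $W^{1,4}$ otherwise. The other subexpressions are bounded in $L^2$ or $L^4$ by H\"older's inequality and induction.
\end{proof}

Recall from \cite{Za,La} that \eqref{eq:main} is the Hamiltonian system $\partial_th=\delta E/\delta\psi$, $\partial_t\psi=-\delta E/\delta h$, with
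\[
E=\frac12\int\big(\psi G(h)\psi+h^2\big)\diff x+\tau\int\big(\sqrt{1+|\nabla h|^2}-1\big)\diff x .
\]

\begin{lemma}\label{le:structure}
If $\|v\|_{H^2}$ is small, then \eqref{eq:main} takes the form
\begin{equation}\label{eq:v}
\partial_tv+i\om v=-i\om\N(v),
\end{equation}
where $\N=\sum_{k\ge2}\N_k$ is an admissible series. The map $\N$ commutes with translations and rotations, and the real-linear operator $\A=D\N(v)$ is symmetric for $\jb{\cdot,\cdot}$.
\end{lemma}

\begin{proof}
Flatten the fluid domain by $y=z+(1+z)h(x)$, $-1<z<0$. Let $V$ be the gradient in $(x,z)$ of the transformed potential. Then $\int\psi G(h)\psi=\jb{V,(I+Q)V}$ in $L^2(\R^2;\mathcal H)$, where $\mathcal H=L^2((-1,0);\C^3)$ and
\[
I+Q=\begin{pmatrix}(1+h)I_2&-(1+z)\nabla h\\[2pt] -(1+z)\nabla h^{T}&\dfrac{1+(1+z)^2|\nabla h|^2}{1+h}\end{pmatrix}.
\]
For a flat surface the corresponding gradient is $V_0=\pi(D)\operatorname{Im}v$, with
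\[
\pi(\xi)=\frac{\big(i\xi\cosh((1+z)r),\ r\sinh((1+z)r)\big)}{\cosh r\,\sqrt{r\tanh r}} .
\]
This is a unit vector in $\mathcal H$ and a Mikhlin multiplier. Indeed, near $\xi=0$ it is $r^{-1}$ times a smooth function vanishing at $0$, and for large $r$ one uses $\|z^je^{zr}\|_{L^2_z}\lesssim r^{-j-1/2}$. The functions $h$ and $\nabla h$ are obtained from $\operatorname{Re}v$ by Mikhlin multipliers as well.

Let $\PP$ be the orthogonal projection onto the gradients of functions vanishing at $z=0$. Put $\kappa_n=(n+\frac12)\pi$. Use the basis $\sqrt2\sin\kappa_nz$ for the horizontal components and $\sqrt2\cos\kappa_nz$ for the vertical one. Then $\PP$ is the multiplier whose symbol is the direct sum over $n\ge0$ of the orthogonal projections of $\C^3$ onto $\C(i\xi,\kappa_n)$. Hence $\|\partial^\alpha\PP(\xi)\|\lesssim\jb\xi^{-|\alpha|}$.

The Laplace problem says that $\PP(I+Q)V=0$ and $V-V_0\in\operatorname{Ran}\PP$. Also $\PP V_0=0$. Therefore $V=(I+\PP Q)^{-1}V_0$ and $\jb{V,(I+Q)V}=\|V_0\|^2+\jb{V_0,QV}$. It follows that
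\begin{equation}\label{Eexp}
\begin{aligned}
E-\tfrac12\|v\|_2^2={}&\frac12\sum_{n\ge0}(-1)^n\jb{V_0,Q(\PP Q)^nV_0}\\
&+\tau\int\Big(\sqrt{1+|\nabla h|^2}-1-\tfrac12|\nabla h|^2\Big)\diff x .
\end{aligned}
\end{equation}
Let $\N(v)$ be the gradient of \eqref{Eexp} for $\jb{\cdot,\cdot}$. Hamilton's equations become $\partial_tv=-i\om(v+\N(v))$, and $\A$ is symmetric because it is a Hessian. The invariances of $\N$ are those of $E$.

Expand $Q$ and the square root in powers of $h$ and $\nabla h$. The part of \eqref{Eexp} of degree $k+1$ has at most $C^k$ terms, with bounded coefficients. Differentiating such a term in one of its factors and transposing gives monomials of degree $k$, built from a fixed finite list of multipliers and bilinear maps.
\end{proof}

\subsection{Bilinear symbols}
We write $B_m(g,g')$ for the operator with symbol $m$, input frequencies $\eta,\zeta$ and output frequency $\xi=\eta+\zeta$. Let $\xi_1,\xi_2,\xi_3$ denote $-\xi,\eta,\zeta$ in some order, and let $r_j=|\xi_j|$. Given a positive function $K$, we say that $m\in K\M$ if
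\[
|\partial_{\xi_1}^\alpha\partial_{\xi_2}^{\alpha'}m|\lesssim_{\alpha,\alpha'}Kr_1^{-|\alpha|}r_2^{-|\alpha'|}
\]
whenever the order is such that $r_1,r_2\lesssim r_3$. If several orders qualify at a point, the conditions are equivalent by the chain rule. The class $\M$ is an algebra, and it contains the Mikhlin functions of each frequency. It is stable under composition with smooth functions, and $1/m\in K^{-1}\M$ if $m\in K\M$ and $|m|\gtrsim K$. In particular
\[
\N_2(v)=\sum_{\iota_1,\iota_2=\pm}B_m(v^{\iota_1},v^{\iota_2}),\qquad m=m_{\iota_1\iota_2}\in\M .
\]
We suppress the signs from the symbols. In sums over input frequencies $\mu,\la$ we treat only $\mu\le\la$, since the other half is symmetric.

\begin{lemma}\label{le:bil}
Let $\widehat g$ and $\widehat{g'}$ be supported in $|\eta|\sim\mu$ and $|\zeta|\sim\la$, with $\mu\le\la$. If $c\in K\M$ there, with $K$ constant, then
\[
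\|B_c(g,g')\|_s\lesssim K\|g\|_p\|g'\|_q,\qquad\frac1s=\frac1p+\frac1q,\quad s\in\{2,4\}.
\]
\end{lemma}

\begin{proof}
Cut $c$ off smoothly to the two annuli and use $(\xi,\eta)$ as coordinates. Expand in a Fourier series in $\eta$ on a square of side $\sim\mu$. This gives $c=\sum_{n\in\mathbb Z^2}c_n(\xi)e^{iy_n\cdot\eta}$, where $c_n$ is a Mikhlin multiplier of size $K\jb n^{-3}$. Thus $B_c(g,g')=\sum_nc_n(D)[g(\cdot+y_n)g']$.
\end{proof}

For fixed signs define
\begin{gather*}
\Phi=\om(\xi)-\iota_1\om(\eta)-\iota_2\om(\zeta),\qquad\Theta=\Gamma(\xi)-\iota_1\Gamma(\eta)-\iota_2\Gamma(\zeta),\\
A=\eta\wedge\zeta=\eta_1\zeta_2-\eta_2\zeta_1 .
\end{gather*}
Here $\Phi$ is the phase, $\Theta$ measures the failure of scaling invariance, and $A$ is a null symbol. The next lemma is the algebraic core of the proof.

\begin{lemma}\label{le:split}
There are symbols $a,b,a_0,b_0$ such that
\[
\Theta=a\Phi+bA,\qquad1=a_0\Phi+b_0A,\qquad a\in\M,\quad b\in(\max_jr_j)^{-1}\M .
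\]
For $R\ge1$, we have $a_0,b_0\in R^4\M$ on the set where $R^{-1}\lesssim r_1,r_2,r_3\lesssim R$.
\end{lemma}

\begin{proof}
By a homogeneous partition of unity we may assume $r_1\le1.1\min(r_2,r_3)$. Then $r_2\sim r_3$.

\textbf{Case 1: $\om(r_2)$ and $\om(r_3)$ have the same sign in $\Phi$.} Since $r\om'\le2\om$, we have $\om(r_1)\le1.21\min(\om(r_2),\om(r_3))$. So $|\Phi|\sim\om(r_2)$, while $\Phi\in\om(r_2)\M$ and $\Theta\in r_2\M$. Take $a=\Theta/\Phi$, $a_0=1/\Phi$ and $b=b_0=0$.

\textbf{Case 2: they have opposite signs.} After changing the overall sign and possibly exchanging the indices $2$ and $3$,
\[
\Phi=\om(r_1)+\om(r_2)-\om(r_3),\qquad\Theta=\Gamma(r_1)+\Gamma(r_2)-\Gamma(r_3).
\]
Let $\sigma=(r_1+r_2-r_3)/r_1\in[0,2]$. We have $\sigma\in\M$, because $r_2-r_3=-\xi_1\cdot(\xi_2-\xi_3)/(r_2+r_3)$. Let $\Phi^*,\Theta^*$ be obtained from $\Phi,\Theta$ by replacing $r_3$ with $r_1+r_2$. Then
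\begin{equation}\label{star}
\Phi=\Phi^*+r_1\sigma\om_*,\qquad\Theta=\Theta^*+r_1\sigma\Gamma_*,
\end{equation}
where $\om_*\in\jb{r_2}^{1/2}\M$ and $\Gamma_*\in\M$ are the averages of $\om'$ and $\Gamma'$ over $[r_3,r_1+r_2]$.

The functions $\om$ and $\Gamma$ extend to smooth odd functions, and their linear parts do not contribute to $\Phi^*,\Theta^*$. The remainders $\tilde\om=\om-r$ and $\tilde\Gamma=\Gamma-r/2$ satisfy
\[
|\tilde\om^{(j)}|\lesssim r^{3-j}\jb r^{-3/2},\qquad|\tilde\Gamma^{(j)}|\lesssim r^{3-j}\jb r^{-2}.
\]
From $\Phi^*=\tilde\om(r_1)-r_1\int_0^1\tilde\om'(r_2+sr_1)\diff s$ and the same formula for $\Theta^*$ we get
\[
\Phi^*\in r_1r_2^2\jb{r_2}^{-3/2}\M,\qquad\Theta^*\in r_1r_2^2\jb{r_2}^{-2}\M .
\]
By \eqref{omega},
\[
-\Phi^*=\int_0^{r_1}\!\!\int_0^{r_2}\om''(s+s')\diff s\diff s'\sim r_1r_2^2\jb{r_2}^{-3/2}.
\]
Hence $\Theta^*/\Phi^*\in\jb{r_2}^{-1/2}\M$. We also see that $\Phi\in r_1\jb{r_2}^{1/2}\M$ and $\Theta\in r_1\M$.

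Where $\sigma\ge3/2$ we have $r_2-r_3\ge r_1/2$, so $\Phi\gtrsim r_1\jb{r_2}^{1/2}$. There we divide by $\Phi$ as in Case 1.

Where $\sigma\le7/4$ we use Heron's formula
\[
4A^2=r_1^2\sigma(2-\sigma)\big((r_2+r_3)^2-r_1^2\big).
\]
The last factor is comparable to $r_2^2$, and $A\in r_1r_2\M$. So $r_1\sigma=qA$ with $q\in r_2^{-1}\M$, and \eqref{star} gives
\[
\Theta=\frac{\Theta^*}{\Phi^*}\Phi+\Big(\Gamma_*-\frac{\Theta^*}{\Phi^*}\om_*\Big)qA,\qquad1=\frac1{\Phi^*}\Phi-\frac{\om_*q}{\Phi^*}A .
\]
These coefficients obey the stated bounds. A smooth cutoff in $\sigma$ joins the two regions.
\end{proof}

A null symbol gains a factor $1/t$. Put $d_\la=\|\nabla\widehat{f_\la}\|_2+\la^{-1}\|f_\la\|_2$.

\begin{lemma}\label{le:null}
If $\mu\le\la$ and $c$ is as in Lemma \ref{le:bil}, then
\[
t\|B_{cA}(v_\mu^{\iota_1},v_\la^{\iota_2})\|_2\lesssim K\mu\la\jb\la^{-1/2}\big(d_\mu\|v_\la\|_\infty+d_\la\|v_\mu\|_\infty\big).
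\]
\end{lemma}

\begin{proof}
Up to a constant and the factor $e^{-it\om(\xi)}$, the Fourier transform of $B_{cA}(v_\mu^{\iota_1},v_\la^{\iota_2})$ is
\[
\int e^{it\Phi}cA\,\widehat{f_\mu^{\iota_1}}(\eta)\widehat{f_\la^{\iota_2}}(\xi-\eta)\diff\eta .
\]
For fixed $\xi$ we have $\nabla_\eta\Phi=\iota_2\nabla\om(\zeta)-\iota_1\nabla\om(\eta)$. Since $\om$ is radial,
\[
tAe^{it\Phi}=\frac{\iota_2|\zeta|}{i\om'(|\zeta|)}\,\eta\wedge\nabla_\eta e^{it\Phi}.
\]
Integrate by parts. The new symbol lies in $K\mu\la\jb\la^{-1/2}\M$, and differentiating it costs $\mu^{-1}$. Now apply Lemma \ref{le:bil}. We put the differentiated profile in $L^2$, or $v_\mu$ in $L^2$ if the derivative falls on the symbol.
\end{proof}

\section{Decay estimates}\label{s:decay}

\begin{lemma}\label{le:disp}
For $t>0$ and $2\le p\le\infty$,
\begin{gather}
\|e^{-it\om}g_\la\|_p\lesssim(\jb\la^{1/2}/t)^{1-2/p}\|g_\la\|_{p'},\label{Lp}\\
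\|e^{-it\om}g_\la\|_{L^4(\R\times\R^2)}\lesssim\jb\la^{1/8}\|g_\la\|_2 .\label{Str}
\end{gather}
Moreover, for each $c_0>0$,
\begin{equation}\label{ext}
\sup_{|x|\ge c_0t}|e^{-it\om}g_\la(x)|\le C(c_0)\,t^{-1}\jb\la\,\|g^{[\la]}\|_Y .
\end{equation}
\end{lemma}

\begin{proof}
We use \cite[Theorem 2.2]{GNT1}. It states that if $\om',\om''$ are positive and essentially constant on dyadic intervals, and $|\om^{(1+k)}|\lesssim r^{-k}\om'$ for all $k$, then the kernel of $e^{-it\om}P_\la$ on $\R^2$ is $O\big(t^{-1}(\om'(\la)\om''(\la)/\la)^{-1/2}\big)$. With \eqref{omega} and interpolation this gives \eqref{Lp}. Then \eqref{Str} follows by the $TT^*$ argument.

For \eqref{ext}, write $F=g^{[\la]}=\sum_kF_k(r)e^{ik\theta}$ and $\rho=\la|x|\ge c_0\la t$. If $\rho\le1$, the trivial bound $\la^2\|F\|_2\le\la^2\rho^{-1}\|F\|_2$ suffices. Let $\rho\ge1$. In terms of Bessel functions,
\[
|e^{-it\om}g_\la(x)|\lesssim\la^2\sum_k\Big|\int_{1/2}^2J_k(\rho r)e^{-it\om(\la r)}F_k(r)r\diff r\Big| .
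\]

\textbf{Step 1: $k^2>\rho$.} Van der Corput's lemma, applied to the phase $s\sin\theta-k\theta$, gives $|J_k(s)|\lesssim s^{-1/3}$ uniformly in $k$. By Cauchy--Schwarz these modes contribute at most
\[
C\la^2\rho^{-1/3}\Big(\sum_{k^2>\rho}|k|^{-11/3}\Big)^{1/2}\|F\|_Y\lesssim\la^2\rho^{-1}\|F\|_Y\lesssim\la t^{-1}\|F\|_Y .
\]

\textbf{Step 2: $k^2\le\rho$.} The function $u(s)=\sqrt sJ_k(s)$ solves $u''+u=(k^2-\frac14)s^{-2}u$. Put $b_\pm=\frac12e^{\mp is}(u\mp iu')$. Then
\[
u=e^{is}b_++e^{-is}b_-,\qquad|b_\pm'|\lesssim\jb k^2s^{-2}(|b_+|+|b_-|),
\]
and $|b_\pm|\to(2\pi)^{-1/2}$ as $s\to\infty$. By Gronwall's lemma, $b_\pm$ are bounded and of bounded variation on $[\rho/2,\infty)$, uniformly in $k$ and $\rho$.

Write $F_k$ as the one-dimensional Fourier integral of $\check F_k(y)$. The resulting phases $(y\pm\rho)r-t\om(\la r)$ have second derivative of size $t\la^3\jb\la^{-3/2}$. By van der Corput's lemma these modes contribute at most
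\[
C\la^2\rho^{-1/2}\big(t\la^3\jb\la^{-3/2}\big)^{-1/2}\sum_k\|\check F_k\|_1\lesssim t^{-1}\jb\la^{3/4}\sum_k\|F_k\|_{H^{11/18}(\R)} .
\]
Finally,
\[
\|F_k\|_{H^{11/18}}\le\jb k^{-11/18}\|F_k\|_{H^{11/12}}^{2/3}\big(\jb k^{11/6}\|F_k\|_2\big)^{1/3}.
\]
On the annulus we have $\sum_k\|F_k\|_{H^{11/12}}^2\lesssim\|F\|_{H^{11/12}}^2$, by interpolation between $L^2$ and $H^1$. So H\"older's inequality in $k$ bounds the sum by $C\|F\|_Y$.
\end{proof}

We now draw the consequences of \eqref{boot}. We write $\N=\N(v(t))$.

\begin{lemma}\label{le:apriori}
On $[0,T^*]$ we have
\begin{gather}
\|v_\la\|_2\lesssim\la^{11/12}\jb\la^{-20}\|f\|_Z,\qquad\|v_\la\|_4\lesssim\jb t^{-1/2}\la^{5/12}\jb\la^{-19}\|f\|_Z,\label{L4}\\
\int_0^t\jb s^q\beta(s)\diff s\lesssim\e_1\jb t^q\qquad(q=p_0,\ 2p_0),\label{intbeta}\\
\|\N\|_{H^8}\lesssim\e_1^2\jb t^{-1},\qquad\sum_\mu\jb\mu^{3/2}\|P_\mu\om\N\|_4\lesssim\e_1\jb t^{-1/2}\beta,\label{Nbounds}\\
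\|\A\|_{L^2\to L^2}\lesssim\e_1,\qquad\|\partial_t\A\|_{L^2\to L^2}\lesssim\beta .\label{Abounds}
\end{gather}
\end{lemma}

\begin{proof}
We have $\|f_\la\|_2=\la\|f^{[\la]}\|_2$ and $\|f_\la\|_{4/3}\lesssim\la^{1/2}\|f^{[\la]}\|_{H^{11/12}}$. So \eqref{L4} follows from \eqref{Lp}, or from Bernstein's inequality if $t\le1$. In particular
\begin{equation}\label{sumL4}
\sum_\la\jb\la^{10}\|v_\la\|_4\lesssim\e_1\jb t^{-1/2},\qquad\|v\|_\B+\|v\|_{H^{10}}\lesssim\e_1 .
\end{equation}
Thus admissible series converge geometrically and can be estimated term by term with Lemma \ref{le:holder}. For \eqref{intbeta}, sum over dyadic time intervals and use $\beta\lesssim\e_1$ for $t\le1$.

The first bounds in \eqref{Nbounds} and \eqref{Abounds} follow from Lemma \ref{le:holder}(a) and the Leibniz rule. Next,
\[
\|\partial^\alpha v\|_\B\lesssim\beta\quad(1\le|\alpha|\le4),\qquad\|v(\cdot-y)-v\|_\B\lesssim|y|^{1/8}\beta .
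\]
So Lemma \ref{le:holder}(b) gives
\[
\|\nabla^4\N\|_4+\sup_y|y|^{-1/8}\|\N(\cdot-y)-\N\|_4\lesssim\e_1\jb t^{-1/2}\beta .
\]
Hence $\|P_\mu\N\|_4\lesssim\min(\mu^{-4},\mu^{-1/8})\e_1\jb t^{-1/2}\beta$, which proves the second bound in \eqref{Nbounds}. By \eqref{eq:v} and Bernstein's inequality, $\|\partial_tv\|_\B\lesssim\beta$. Since $(\partial_t\A)g=D^2\N(v)[\partial_tv,g]$, the last bound follows from Lemma \ref{le:holder}(a).
\end{proof}

\section{Estimates on $\|v\|_{H^{N_0}}$ and $\|f\|_W$}

\begin{theorem}\label{th:energy}
Under the assumption \eqref{boot}, $\|v(t)\|_{H^{N_0}}+\|f(t)\|_W\lesssim\e_0\jb t^{p_0}$.
\end{theorem}

The bound holds at $t=0$ by \eqref{data}. Lemma \ref{le:weights} supplies the qualitative spatial decay needed in the computations below. Recall that $\e_1^2\le\e_0$ and $\e_1^3=\e_0^2$.

\subsection{The Sobolev norm}
A \emph{monomial of weight $n$} is a monomial in which $n$ factors $\om$ have been inserted, each one acting on a subexpression or on the whole.

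\begin{lemma}\label{le:tame}
Let $\T$ be a monomial of degree $k\ge2$ and weight $n\le N_0$. Then
\[
\|\T(v,\dots,v)\|_2\le C^k\e_1^{k-1}\|v\|_{H^{3n/2}} .
\]
If no input is acted on by all $n$ factors, then also
\[
\|\T(v,\dots,v)\|_2\le C^k\e_1^{k-2}\beta\|v\|_{H^{3(n-1)/2}} .
\]
\end{lemma}

\begin{proof}
Decompose every input dyadically. Fix which inputs carry the highest frequency $\la$ and the second highest frequency $\mu$; there are at most $k^2$ choices. A subexpression has frequencies at most $2k\la$, and at most $2k\mu$ if it does not contain the highest input. On frequencies at most $L$, the operator $\om$ is $\om(L)$ times a Mikhlin multiplier with uniform bounds.

Let $n'$ be the number of factors $\om$ that do not act on the highest input. By Lemma \ref{le:holder}, the $L^2$ norm of the dyadic piece is at most
\[
C^k\om(\la)^{n-n'}\om(\mu)^{n'}\|v_\la\|_2\|v_\mu\|_\B\prod_i\|v_{\la_i}\|_{W^{1,4}},
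\]
where $\la_i$ are the other frequencies. The factor $\om(\la)^{n-n'}\om(\mu)^{n'}$ is $O(\jb\la^{3n/2})$. If $n'\ge1$ it is $O(\jb\la^{3(n-1)/2}\om(\mu))$.

Sum first in $\la$. For $\la\ge8k\mu$ the outputs have frequency $\sim\la$ and are almost orthogonal, and there are $O(\log k)$ other values of $\la$. Then sum in the remaining frequencies, using \eqref{sumL4} and $\sum_\mu\om(\mu)\|v_\mu\|_\B\lesssim\beta$.
\end{proof}

Let $j=2N_0/3$. By \eqref{eq:v} and induction, $\partial_t^lv-(-i\om)^lv$ is an admissible series of monomials of weight $l$, for $1\le l\le j$. Here we use that substituting one such series into another preserves the geometric bound on the coefficients. These series converge in $H^4$ by Lemma \ref{le:tame}. With $u=\partial_t^jv$, the same lemma gives
\[
\|u-(-i\om)^jv\|_2\lesssim\e_1\|v\|_{H^{N_0}} .
\]
The conserved energy $E$ is comparable to $\|v\|_2^2$. By \eqref{Abounds} we therefore have
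\[
\|v\|_{H^{N_0}}^2\sim E+\jb{u,(I+\A)u}.
\]

Differentiating \eqref{eq:v} $j$ times gives $\partial_tu+i\om(I+\A)u=-i\om R_j$. The remainder $R_j$ consists of terms $\N_k(\partial_t^{j_1}v,\dots,\partial_t^{j_k}v)$ with $\sum j_i=j$ and at least two nonzero $j_i$. So $\om R_j$ is a series of monomials of weight $j+1$, in which no input is acted on by all the factors $\om$. Lemma \ref{le:tame} yields $\|\om R_j\|_2\lesssim\beta\|v\|_{H^{N_0}}$.

Since $\A$ is symmetric and $i\om$ is antisymmetric,
\[
\frac{\mathrm d}{\mathrm dt}\jb{u,(I+\A)u}=\jb{u,(\partial_t\A)u}-2\jb{i\om R_j,(I+\A)u}\lesssim\beta\|v\|_{H^{N_0}}^2 .
\]
By \eqref{intbeta}, $\|v\|_{H^{N_0}}^2\lesssim\e_0^2+\e_1^3\jb t^{2p_0}$, as required.

\subsection{The linearized equation and rotations}
Conjugating the linearized operator by $\om$ gives
\[
\Lin w=\partial_tw+i(I+\A)\om w .
\]

\begin{lemma}\label{le:lin}
For $w\in C^1([0,T^*];H^2)$,
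\[
\|w(t)\|_2\lesssim\|w(0)\|_2+\int_0^t\big(\beta\|w\|_2+\|\Lin w\|_2\big)\diff s .
\]
\end{lemma}

\begin{proof}
Let $y=iw$ and $\tilde y=(I+\A)^{-1}y$, so that $\jb{y,\tilde y}\sim\|w\|_2^2$. We have $\partial_ty=(I+\A)\om w+i\Lin w$, and therefore
\[
\frac{\mathrm d}{\mathrm dt}\jb{y,\tilde y}=2\jb{\om w,iw}+2\jb{i\Lin w,\tilde y}-\jb{\tilde y,(\partial_t\A)\tilde y}.
\]
The first term vanishes, and the last one is controlled by \eqref{Abounds}.
\end{proof}

By rotation invariance, $\Lin(\om^{-1}\Omega^2v)=-iD^2\N(v)[\Omega v,\Omega v]$. Its $L^2$ norm is $O(\|\Omega v\|_4^2)$ by Lemma \ref{le:holder}. Integration by parts in the angle gives $\|\Omega v_\la\|_4^2\le3\|v_\la\|_\infty\|\Omega^2v_\la\|_2$. Hence, by Cauchy--Schwarz,
\[
\|\Omega v\|_4^2\lesssim\|f\|_W\Big(\sum_\la\big(\om(\la)\|v_\la\|_\infty\big)^{1/2}\Big)^2\lesssim\beta\|f\|_W .
\]
Lemma \ref{le:lin} and \eqref{intbeta} now give
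\begin{equation}\label{rot}
\|\om^{-1}\Omega f\|_2\le\|\om^{-1}\Omega^2f\|_2\lesssim\e_0\jb t^{p_0}.
\end{equation}

\subsection{The corrected scaling vector field}
Since $|\xi|^2|\nabla\widehat f|^2=|\widehat{Sf}|^2+|\Omega\widehat f|^2$, it remains to bound $\|\om^{-1}Sf\|_2$. We have
\begin{equation}\label{Sf}
e^{-it\om}Sf=Sv-it(r\om')(D)v .
\end{equation}
With $a$ from Lemma \ref{le:split}, define
\[
U=\sum_{\iota_1,\iota_2}B_{iam}(v^{\iota_1},v^{\iota_2}),\qquad w=\om^{-1}\big(Sv+\tfrac32t\partial_tv+it\Gamma v\big)+tU .
\]
By \eqref{eq:v} and \eqref{Sf},
\begin{equation}\label{wSf}
\om^{-1}e^{-it\om}Sf=w-tU+\tfrac32it\N .
\end{equation}
Lemma \ref{le:bil} and \eqref{sumL4} give
\begin{equation}\label{Ubounds}
\|U\|_{H^8}\lesssim\e_1^2\jb t^{-1},\qquad\|\om U\|_4\lesssim\sum_{\mu\le\la}\om(\la)\|v_\mu\|_4\|v_\la\|_\infty\lesssim\e_1\jb t^{-1/2}\beta .
\end{equation}
In particular $w$ and $\om^{-1}e^{-it\om}Sf$ differ by $O(\e_1^2)$ in $L^2$, and $\|w\|_2\lesssim\e_1\jb t^{p_0}$. We claim that
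\begin{equation}\label{Lw}
\|\Lin w\|_2\lesssim\e_1^2\jb t^{-1}+\e_1\jb t^{p_0}\beta .
\end{equation}
Given this, Lemma \ref{le:lin} and \eqref{intbeta} yield
\begin{equation}\label{wbound}
\|w(t)\|_2\lesssim\e_0\jb t^{p_0},
\end{equation}
which together with \eqref{rot} completes the proof of Theorem \ref{th:energy}.

\textbf{Step 1: the equation for $w$.} The operator $x\cdot\nabla$ is a derivation, and $[S,M(D)]=-(\xi\cdot\nabla M)(D)$. Hence $S\N=\A Sv+\mathcal R$, where $\mathcal R$ is an admissible series. Using also $[S,\om]=\Gamma-\frac32\om$, we find
\begin{align*}
\Lin\big(\om^{-1}(S+\tfrac32t\partial_t)v\big)&=-i\om^{-1}\Gamma(v+\N)-i\mathcal R,\\
\Lin\big(it\om^{-1}\Gamma v\big)&=i\om^{-1}\Gamma v+t\big(\Gamma\N+i\A(i\Gamma v)\big).
\end{align*}
The linear terms cancel in the sum. The quadratic part of $\Gamma\N+i\A(i\Gamma v)$ is $\sum B_{m\Theta}(v^{\iota_1},v^{\iota_2})$. Next, for a symbol $c$, equation \eqref{eq:v} gives
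\begin{equation}\label{nf}
\begin{aligned}
(\partial_t+i\om)B_c(v^{\iota_1},v^{\iota_2})={}&B_{ic\Phi}(v^{\iota_1},v^{\iota_2})+\mathcal C_c,\\
\mathcal C_c:={}&B_c\big((-i\om\N)^{\iota_1},v^{\iota_2}\big)+B_c\big(v^{\iota_1},(-i\om\N)^{\iota_2}\big).
\end{aligned}
\end{equation}
We apply this with $c=iam$ and use $\Theta-a\Phi=bA$. The result is
\[
\Lin w=\big(U-i\om^{-1}\Gamma\N-i\mathcal R\big)+t\,\mathcal C+t\sum B_{mbA}(v^{\iota_1},v^{\iota_2}),
\]
where, with $\N_{\ge3}=\N-\N_2$,
\[
\mathcal C=\Gamma\N_{\ge3}+iD\N_{\ge3}(v)[i\Gamma v]+\sum\mathcal C_{iam}+i\A\om U .
\]
The first bracket is $O(\e_1^2\jb t^{-1})$ in $L^2$, by Lemma \ref{le:holder}, \eqref{sumL4} and \eqref{Ubounds}.

\textbf{Step 2: the cubic terms.} Since $|\Gamma(\xi)|\lesssim|\xi|$, we have $\|\Gamma\N_{\ge3}\|_2\lesssim\|\nabla\N_{\ge3}\|_2$. In the first two terms of $\mathcal C$ we put the input $\nabla v$ or $\Gamma v$ in $\B$ and two other inputs in $L^4$. For $\mathcal C_{iam}$ we use Lemma \ref{le:bil} in $L^4\times L^4$, together with \eqref{Nbounds}. For the last term we use $\|\A\om U\|_2\lesssim\|v\|_{W^{1,4}}\|\om U\|_4$ and \eqref{Ubounds}. In each case the bound is $C\e_1^2\jb t^{-1}\beta$. So $t\|\mathcal C\|_2\lesssim\e_1^2\beta$.

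\textbf{Step 3: the null form.} Let $W_\la$ be the $L^2$ norm of $\jb\xi^{-1/2}\nabla\widehat f$ on $\{\la/2\le|\xi|\le2\la\}$. Then $\sum_\la W_\la^2\lesssim\|f\|_W^2$, and by \eqref{L4}
\begin{equation}\label{dla}
d_\la\lesssim\jb\la^{1/2}e_\la,\qquad e_\la:=W_\la+\e_1\la^{-1/12}.
\end{equation}
For $\mu\le\la$ we have $mb\in\la^{-1}\M$, so Lemma \ref{le:null} gives
\[
t\|B_{mbA}(v_\mu^{\iota_1},v_\la^{\iota_2})\|_2\lesssim\mu e_\mu\|v_\la\|_\infty+\mu e_\la\|v_\mu\|_\infty .
\]
For fixed $\mu$, the terms with $\la\ge8\mu$ have frequency $\sim\la$ and are almost orthogonal. The full sum is therefore bounded by a constant times
\begin{multline*}
\sum_{\mu\le\la}\mu e_\mu\|v_\la\|_\infty+\sum_\mu\mu\|v_\mu\|_\infty\Big(\sum_{\la\ge\mu}e_\la^2\Big)^{1/2}\\
\lesssim(\|f\|_W+\e_1)\sum_\la(\la+\la^{11/12})\|v_\la\|_\infty\lesssim\e_1\jb t^{p_0}\beta .
\end{multline*}
This proves \eqref{Lw}.

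\section{Estimates on $\|f\|_Z$}

\begin{theorem}\label{th:Z}
Assume \eqref{boot}, and let $T\le T^*$. If $T/2\le t_1\le T$, or if $0\le t_1\le T\le1$, then
\[
\|f(T)-f(t_1)\|_Z\lesssim\e_0\jb T^{-1/1000}.
\]
Moreover $\|f(t)\|_Z\lesssim\e_0$ on $[0,T^*]$.
\end{theorem}

Put $g=f(T)-f(t_1)$. By \eqref{eq:v} and \eqref{Nbounds},
\begin{equation}\label{trivial}
\om^{-1}g=-i\int_{t_1}^Te^{it\om}\N\diff t,\qquad\|\om^{-1}g\|_2\lesssim\e_1^2 .
\end{equation}
This bound uses only the factor $\om$ in front of the nonlinearity, and it is all we need at low frequency. At intermediate frequencies we use oscillation.

\begin{lemma}\label{le:mid}
If $T\ge1$ and $T^{-1/10}\le\nu\le T^{1/10}$, then $\|\om^{-1}g_\nu\|_2\lesssim\e_1^2T^{-1/24}$.
\end{lemma}

\begin{proof}
Let $R=T^{1/10}$. Since $\|\N_{\ge3}\|_2\lesssim\e_1^3t^{-3/2}$, only the quadratic terms matter. By Lemma \ref{le:bil} and \eqref{L4}, those with an input frequency outside $[R^{-1},R]$ contribute $O(\e_1^2R^{-5/12})=O(\e_1^2T^{-1/24})$.

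There remain $O(\log^2(2R))$ pairs with $R^{-1}\le\mu\le\la\le R$. For each one, write $m=ma_0\Phi+mb_0A$. In the first part we integrate by parts in time, using \eqref{nf} with frequency-localized inputs. By Lemmas \ref{le:bil} and \ref{le:split} and by \eqref{Nbounds}, this part is at most
\[
CR^4\Big(\e_1^2T^{-1}+\e_1^2T^{-1}\int_{T/2}^T\beta\Big)\lesssim\e_1^2R^4T^{-1}.
\]
In the second part we use Lemma \ref{le:null}. We have $\mu\la\jb\la^{-1/2}\le R^{3/2}$, and $d_\mu+d_\la\lesssim\e_1R^{1/2}T^{p_0}$ by \eqref{dla}. Also $\|v_\mu\|_\infty+\|v_\la\|_\infty\lesssim R^{1/8}\beta$. So this part is $O(\e_1^2R^{49/8}T^{-1+p_0})$. The total over all pairs is $O(\e_1^2R^7T^{-1+p_0})$, which is better than required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Z}]
By H\"older's inequality,
\[
\|F\|_Y\lesssim\|F\|_2^{1/12}\big(\|F\|_{H^1}+\|\Omega^2F\|_2\big)^{11/12}.
\]
For any function $g$, rescaling gives $\|g^{[\nu]}\|_2\lesssim\jb\nu^{1/2}\|\om^{-1}g_\nu\|_2$ and
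\begin{equation}\label{H1}
\|g^{[\nu]}\|_{H^1}+\|\Omega^2g^{[\nu]}\|_2\lesssim\jb\nu^{1/2}\Big(\|g\|_W+\sup_\la\|\om^{-1}g_\la\|_2\Big).
\end{equation}
Hence
\begin{equation}\label{interp}
\|g^{[\nu]}\|_Y\lesssim\jb\nu^{1/2}\|\om^{-1}g_\nu\|_2^{1/12}\Big(\|g\|_W+\sup_\la\|\om^{-1}g_\la\|_2\Big)^{11/12}.
\end{equation}
For the data, \eqref{data} gives $\|\widehat{f}(0)\|_\infty\lesssim\e_0$ and $\|\om^{-1}f_\nu(0)\|_2\lesssim\e_0\jb\nu^{-N_0}$. So $\|f(0)\|_Z\lesssim\e_0$.

Now let $g=f(T)-f(t_1)$. Theorem \ref{th:energy}, \eqref{trivial} and \eqref{interp} give
\[
z_\nu:=\nu^{1/12}\jb\nu^{20}\|g^{[\nu]}\|_Y\lesssim\nu^{1/12}\jb\nu^{21}\|\om^{-1}g_\nu\|_2^{1/12}\big(\e_0\jb T^{p_0}\big)^{11/12}.
\]
For $\nu\ge1$ we also have $\|\om^{-1}g_\nu\|_2\lesssim\e_0\jb T^{p_0}\nu^{-N_0}$. Together with \eqref{trivial}, this settles the case $T\le1$. For $T\ge1$ put $\kappa=10^{-4}$. We use \eqref{trivial}, Lemma \ref{le:mid} and the last bound in turn:
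\[
z_\nu\lesssim\e_0T^{p_0}\times\begin{cases}T^{-1/120},&\nu\le T^{-1/10},\\ T^{22\kappa-1/288},&T^{-1/10}\le\nu\le T^\kappa,\\ T^{\kappa(22-N_0/12)},&\nu\ge T^\kappa.\end{cases}
\]
Since $p_0\le10^{-4}$ and $N_0\ge10^4$, each bound is $O(\e_0T^{-1/1000})$. Summing over dyadic time intervals gives $\|f(t)\|_Z\lesssim\e_0$.
\end{proof}

\section{Estimates on $\beta$}\label{s:beta}

\begin{theorem}\label{th:beta}
Under the assumption \eqref{boot}, $\int_{T/2}^T\beta\lesssim\e_0$ for all $T\le T^*$.
\end{theorem}

\begin{proof}
For bounded $T$ this follows from Theorem \ref{th:energy} and Bernstein's inequality. So let $T$ be large and $t\in I=[T/2,T]$. Write $\varrho_\la=\la^{1/8}\jb\la^6$, and let $c_0>0$ be a small constant to be chosen.

\textbf{Step 1: extreme frequencies and the exterior region.} By Bernstein's inequality, \eqref{L4} and Theorems \ref{th:energy} and \ref{th:Z},
\[
\|v_\la\|_\infty\lesssim\e_0\min\big(\la^{23/12},\,T^{p_0}\la^{1-N_0}\big).
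\]
So the frequencies $\la\le T^{-1/2}$ and $\la\ge T^{1/1000}$ contribute $O(\e_0/T)$ to $\beta$. By \eqref{ext} and Theorem \ref{th:Z},
\[
\sum_\la\varrho_\la\sup_{|x|\ge c_0t}|v_\la|\le C(c_0)\e_0/T .
\]

\textbf{Step 2: an identity in the interior region.} Let $T^{-1/2}\le\la\le T^{1/1000}$. Put $\varsigma=\chi(\xi/\la)/(r\om')$ and $\tilde P_\la=\om\varsigma(D)$. By \eqref{omega}, $\tilde P_\la$ is a frequency-localized multiplier with kernel uniformly bounded in $L^1$. Applying $\varsigma(D)$ to \eqref{Sf} and using \eqref{wSf}, we get
\[
itv_\la=S\varsigma(D)v+(r\partial_r\varsigma)(D)v-\tilde P_\la\big(w-tU+\tfrac32it\N\big).
\]
Since $r\om'\gtrsim r$, the first two terms are bounded pointwise by
\[
C(|x|+\la^{-1})\sum_{\la/2\le\la'\le2\la}\|v_{\la'}\|_\infty .
\]
By \eqref{Nbounds} and \eqref{Ubounds}, $\|\tilde P_\la U\|_\infty+\|\tilde P_\la\N\|_\infty\lesssim\e_1^2\la\jb\la^{-8}T^{-1}$. Divide by $t$, restrict to $|x|\le c_0t$, sum with the weights $\varrho_\la$, and add the bounds of Step 1. This gives
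\[
\beta\le C_0(c_0+T^{-1/2})\beta+C(c_0)\frac{\e_0}T+\frac CT\sum_{\la\le T^{1/1000}}\varrho_\la\|\tilde P_\la w\|_\infty,
\]
with $C_0$ independent of $c_0$. We fix $c_0=1/(4C_0)$. For large $T$ the first term on the right is then absorbed by the left side.

\textbf{Step 3: the Strichartz estimate for $w$.} We have $(\partial_t+i\om)w=\Lin w-i\A\om w$. Lemma \ref{le:holder} and the Leibniz rule give
\[
\|\A\|_{H^2\to H^2}\lesssim\sum_\mu\jb\mu^3\|v_\mu\|_\infty\lesssim T^{1/16}\beta+\e_0T^{-23/24},
\]
where we split the sum at $\mu=T^{-1/2}$. By the symmetry of $\A$ and duality,
\[
\|\tilde P_\la\A\om w\|_2\lesssim\jb\la^2\|\A\|_{H^2\to H^2}\|w\|_2 .
\]
Together with \eqref{boot}, \eqref{Lw} and \eqref{wbound}, this shows that
\[
\|\tilde P_\la(\partial_t+i\om)w\|_{L^1(I;L^2)}\lesssim\e_0\jb\la^2T^{1/16+p_0}.
\]
By H\"older's inequality in time, Bernstein's inequality, \eqref{Str} and Duhamel's formula,
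\[
\frac1T\int_I\|\tilde P_\la w\|_\infty\diff t\lesssim T^{-1/4}\la^{1/2}\|\tilde P_\la w\|_{L^4(I\times\R^2)}\lesssim\e_0\la^{1/2}\jb\la^{17/8}T^{-3/16+p_0}.
\]
The sum over $\la\le T^{1/1000}$ with the weights $\varrho_\la$ is $O(\e_0T^{-3/16+p_0+9/1000})=O(\e_0)$. Integrating the inequality of Step 2 over $I$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Theorems \ref{th:energy}, \ref{th:Z} and \ref{th:beta} show that \eqref{boot} implies \eqref{improved}. Under \eqref{boot} we have $\|v\|_{H^{10}}\lesssim\e_1$. So $h$ is small in $L^\infty$, and the second equation of \eqref{eq:main} bounds $\|\psi\|_2$ on bounded time intervals. The solution therefore extends beyond $T^*$. By Lemma \ref{le:weights} and \eqref{interp}, $\|v\|_X$ is finite and continuous in $T^*$, and it is $O(\e_0)$ for $T^*=0$. If $\bar\e$ is small, a continuity argument gives a global solution satisfying \eqref{bounds}.

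Since $Z\subset H^{10}$, summing the increments in Theorem \ref{th:Z} gives \eqref{scat}. The $W^{10,4}$ bound in \eqref{decay} follows from \eqref{L4}.

For the pointwise bound we may take $t\ge1$. By \eqref{trivial}, $\|\om^{-1}f_\la\|_2\lesssim\e_0\log(2+t)$. So \eqref{H1} gives $\|f^{[\la]}\|_{H^1}\lesssim\e_0\jb\la^{1/2}t^{p_0}$. With $p=N_0$ we have $\|f_\la\|_{p'}\lesssim\la^{2/p}\|f^{[\la]}\|_{H^1}$. Bernstein's inequality and \eqref{Lp} then yield
\[
\|v_\la\|_\infty\lesssim\e_0t^{-1+3p_0}\la^{4p_0}\jb\la .
\]
We use this for $\la\le t^{2p_0}$, and the $H^{N_0}$ bound for larger $\la$. It follows that
\[
\|h\|_{W^{1,\infty}}+\|\nabla\psi\|_\infty\lesssim\sum_\la\jb\la^{1/2}\|v_\la\|_\infty\lesssim\e_0t^{-1+7p_0}.\qedhere
\]
\end{proof}

\section{Concluding remarks}

The decay in \eqref{bounds} and \eqref{decay} has the linear rate in $L^4$, and in $L^\infty$ after averaging in time and inserting the weight $\la^{1/8}$. The pointwise bound at a fixed time loses a factor $t^{7p_0}$. We have not removed this loss.

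The range $0<\tau\le1/3$ is not covered. For $\tau<1/3$ the function $\om''$ changes sign, so linear waves decay more slowly than $1/t$. There are also collinear resonances, at which the second identity of Lemma \ref{le:split} is impossible. Both phenomena occur in infinite depth and were treated in \cite{DIPP}. For $\tau=1/3$ convexity persists, but $\om''$ vanishes to third order at the origin, and our low frequency estimates no longer close.

For data that are small only in unweighted norms, the solitary waves of \cite{GS,BGSW} rule out scattering in general. Global regularity for such data is not addressed here.

\section{Appendix}

We prove here two technical lemmas used above.

\begin{lemma}\label{le:convex}
If $\tau>1/3$, then \eqref{omega} holds.
\end{lemma}

\begin{proof}
Let $s=2r/\sinh2r\in(0,1)$ and $y=\tau r^2/(1+\tau r^2)\in(0,1)$. Then
\[
\ell:=\frac{r\om'}\om=\frac{1+s}2+y\in\Big(\frac12,2\Big).
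\]
Using $ry'=2y(1-y)$, we find
\[
\frac{r^2\om''}\om=\ell(\ell-1)+r\ell'=\frac{s^2-1+2rs'}4+y(2+s-y).
\]
The right side is strictly increasing in $y$, hence in $\tau$. To prove $\om''>0$ for $\tau>1/3$, it is enough to show that $\ell'\ge0$ when $\tau=1/3$, because $\ell(0)=1$. With $x=2r$, this inequality reads
\[
(12+x^2)^2(x\cosh x-\sinh x)\le48x\sinh^2x .
\]
For $n\ge1$, the coefficients of $x^{2n+1}/(2n)!$ on the two sides are
\[
\frac{288n}{2n+1}+96n(n-1)+8n(n-1)(n-2)(2n-1)\qquad\text{and}\qquad24\cdot4^n .
\]
For $n=1,2,3,4$ the first is at most $96,\ 308,\ 940,\ 2624$, and the second equals $96,\ 384,\ 1536,\ 6144$. For $n\ge4$, each of the three summands grows by a factor less than $4$ when $n$ increases by one. So $\om''>0$.

The estimates \eqref{omega} now follow from $\om=r+\frac12(\tau-\frac13)r^3+O(r^5)$ at zero and $\om=\sqrt\tau\,r^{3/2}+O(r^{-1/2})$ at infinity. Both expansions can be differentiated.
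\end{proof}

\begin{lemma}\label{le:weights}
Let $u=(h,\psi)\in C([0,T];H^\infty)$ solve \eqref{eq:main} with Schwartz data, and let $\|v\|_{H^2}$ be small on $[0,T]$. Then $\jb x^2u\in C^1([0,T];H^\infty)$. Consequently $\om^{-1}Sv$ and $\om^{-1}\Omega^2v$ belong to $C^1([0,T];H^\infty)$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $T$ and on the Sobolev norms of $u$. Let $\varpi=(\jb x^{-1}+\delta)^{-4}$ with $0<\delta\le1$. This weight is bounded, and $\varpi(x+y)\lesssim\jb y^4\varpi(x)$ uniformly in $\delta$.

Write \eqref{eq:main} as $\partial_tu=Lu+F(u)$, where $L$ is the linear part. The entries of $e^{tL}$ are
\[
\cos t\om,\qquad G_0\om^{-1}\sin t\om,\qquad-\Lambda^2\om^{-1}\sin t\om .
\]
These symbols are smooth, and their derivatives of order at most six are $O(\jb\xi^{7/2})$. So the kernel of $e^{tL}(1-\Delta)^{-3}$ is integrable against $\jb y^4$, and
\[
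\|\varpi e^{tL}g\|_2\lesssim\|\varpi(1-\Delta)^3g\|_2 .
\]

By \eqref{Eexp}, $F(u)$ is a series of monomials in $u$ whose multipliers are all smooth at $\xi=0$. The inner ones have order zero. Those acting on the inputs or on the output are $1$, $i\xi$, $\pi G_0^{1/2}$ and their adjoints, of order at most one. A smooth multiplier of order zero is the sum of an $L^p$-bounded operator with compactly supported kernel and an operator with rapidly decreasing kernel. It is therefore bounded for the norms $\|\varpi g\|_2$ and $\|\varpi^{1/2}g\|_4$, uniformly in $\delta$. The proof of Lemma \ref{le:holder}, with the weight shared between two inputs, gives
\[
\|\varpi(1-\Delta)^3F(u)\|_2\lesssim\sum_{|\alpha|\le8}\|\varpi^{1/2}\partial^\alpha u\|_4^2 .
\]
The series converges because all but boundedly many inputs are undifferentiated, and hence small in $W^{1,4}$.

On a unit square $q$, the Gagliardo--Nirenberg inequality gives
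\[
\|\partial^\alpha u\|_{L^4(q)}^2\lesssim\|u\|_{L^2(q)}\|u\|_{W^{20,\infty}},\qquad|\alpha|\le8 .
\]
Summing over squares, we get $\|\varpi^{1/2}\partial^\alpha u\|_4^2\lesssim\|\varpi u\|_2$. Duhamel's formula and Gronwall's lemma now bound $\|\varpi u\|_2$ uniformly in $\delta$. So $\jb x^4u\in L^\infty_tL^2$.

Interpolation with $H^\infty$ gives $\jb x^3u\in C_tH^\infty$. The equation then gives $\jb x^3\partial_tu\in L^\infty_tL^2$, and a second interpolation proves the first claim. The second claim follows because $\xi\cdot\nabla_\xi$ and $\Omega$ each contain a factor of size $|\xi|$, which cancels the singularity of $\om^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, \emph{On the water-wave equations with surface tension}, Duke Math. J. 158 (2011), 413--499.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces. An Introduction}, Springer, 1976.

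\bibitem{BGSW} B. Buffoni, M. D. Groves, S. M. Sun and E. Wahl\'en, \emph{Existence and conditional energetic stability of three-dimensional fully localised solitary gravity-capillary water waves}, J. Differential Equations 254 (2013), 1006--1096.

\bibitem{DIPP} Y. Deng, A. D. Ionescu, B. Pausader and F. Pusateri, \emph{Global solutions of the gravity-capillary water-wave system in three dimensions}, Acta Math. 219 (2017), 213--402.

\bibitem{GMS1} P. Germain, N. Masmoudi and J. Shatah, \emph{Global solutions for the gravity water waves equation in dimension 3}, Ann. of Math. 175 (2012), 691--754.

\bibitem{GMS2} P. Germain, N. Masmoudi and J. Shatah, \emph{Global existence for capillary water waves}, Comm. Pure Appl. Math. 68 (2015), 625--687.

\bibitem{GS} M. D. Groves and S. M. Sun, \emph{Fully localised solitary-wave solutions of the three-dimensional gravity-capillary water-wave problem}, Arch. Ration. Mech. Anal. 188 (2008), 1--91.

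\bibitem{GNT1} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Scattering for the Gross--Pitaevskii equation}, Math. Res. Lett. 13 (2006), 273--285; arXiv:math/0510080.

\bibitem{GNT2} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Scattering theory for the Gross--Pitaevskii equation in three dimensions}, Commun. Contemp. Math. 11 (2009), 657--707.

\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim and D. Tataru, \emph{The lifespan of small data solutions to the KP-I}, Int. Math. Res. Not. (2017), 1--28.

\bibitem{IKT} M. Ifrim, H. Koch and D. Tataru, \emph{Dispersive decay of small data solutions for the KdV equation}, arXiv:1901.05934.

\bibitem{IS} M. Ifrim and J.-C. Saut, \emph{The lifespan of small data solutions for Intermediate Long Wave equation (ILW)}, Comm. Partial Differential Equations (2025).

\bibitem{IP} A. D. Ionescu and F. Pusateri, \emph{Nonlinear fractional Schr\"odinger equations in one dimension}, J. Funct. Anal. 266 (2014), 139--176.

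\bibitem{KOS} S. Katayama, T. Ozawa and H. Sunagawa, \emph{A note on the null condition for quadratic nonlinear Klein--Gordon systems in two space dimensions}, Comm. Pure Appl. Math. 65 (2012), 1285--1302.

\bibitem{Ko} R. Kosecki, \emph{The unit condition and global existence for a class of nonlinear Klein--Gordon equations}, J. Differential Equations 100 (1992), 257--268.

\bibitem{La} D. Lannes, \emph{The Water Waves Problem: Mathematical Analysis and Asymptotics}, Amer. Math. Soc., 2013.

\bibitem{MZZ} M. Ming, P. Zhang and Z. Zhang, \emph{Large time well-posedness of the three-dimensional capillary-gravity waves in the long wave regime}, Arch. Ration. Mech. Anal. 204 (2012), 387--444.

\bibitem{dPN} T. de Poyferr\'e and Q.-H. Nguyen, \emph{A paradifferential reduction for the gravity-capillary waves system at low regularity and applications}, Bull. Soc. Math. France 145 (2017), 643--710.

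\bibitem{RT} F. Rousset and N. Tzvetkov, \emph{Transverse instability of the line solitary water-waves}, Invent. Math. 184 (2011), 257--388.

\bibitem{SW} J.-C. Saut and Y. Wang, \emph{Long time behavior of the fractional Korteweg-de Vries equation with cubic nonlinearity}, arXiv:2003.05910.

\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.

\bibitem{Wa1} X. Wang, \emph{Global solution for the 3D gravity water waves system above a flat bottom}, Adv. Math. 346 (2019), 805--886.

\bibitem{Wa2} X. Wang, \emph{Global regularity for the 3D finite depth capillary water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 847--943.

\bibitem{Wu} S. Wu, \emph{Global wellposedness of the 3-D full water wave problem}, Invent. Math. 184 (2011), 125--220.

\bibitem{Za} V. E. Zakharov, \emph{Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968), 190--194.

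\end{thebibliography}

\end{document}
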